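\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pfl}{P_{\mathrm{fl}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\avg}[1]{\left\langle #1\right\rangle}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Ent}{Ent}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title[Freezing of hard cubes and superballs]{Freezing of hard cubes and superballs in high dimensions via Markov chains}
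\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the gas of parallel hard cubes has a freezing transition in the limit of infinite dimension, at a packing fraction between $3\cdot 2^{-d}$ and $4.61\cdot 2^{-d}$. For $\ell_p$ balls there is a transition on the scale $2^{-d}$ if and only if $p>2$. By analyzing Markov chains that add particles one at a time, we show that the pressure of every symmetric convex body is given by a mean-field variational formula, up to an error that is exponentially small in the dimension. We then use reverse hypercontractivity to bound the transition density, and for one family of bodies to find it exactly.
\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^d$ be a convex body of volume one that is symmetric about the origin. The \emph{hard particle model} with exclusion body $K$, in a bounded region $\Lam$ at fugacity $\lam>0$, is a Poisson process $\X$ of intensity $\lam$ on $\Lam$, conditioned to have no two points whose difference lies in $K$. Equivalently, the particles $x+\frac12K$, $x\in\X$, are disjoint. Each particle has volume $2^{-d}$, so $\rho$ points per unit volume correspond to a packing fraction of $2^{-d}\rho$. A Euclidean ball gives hard spheres, a cube gives parallel hard cubes, and the other $\ell_p$ balls give \emph{superballs}.

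These are the basic models of freezing driven by entropy alone, and much of what is believed about them comes from the limit $d\to\infty$. There the Mayer expansion is expected to stop at the second virial coefficient~\cite{FRW,FP}, a premise on which the mean-field theory of glasses is also built~\cite{PZ}. The resulting predictions depend on the shape. Spheres should remain fluid at every packing fraction of order $2^{-d}$, while Kirkpatrick~\cite{Kirk} argued in 1986 that cubes order on this scale. We prove that this transition exists, and we determine which shapes leave the fluid phase on this scale.

The \emph{pressure} of the model is
\[
P_K(\lam)=\lim_{L\to\infty}L^{-d}\log Z_{[0,L]^d}(\lam),
\]
where $Z_\Lam$ is the partition function~\eqref{eq:Z}; the limit exists by~\cite{Ruelle}. The \emph{fluid pressure} is the prediction of the second virial approximation for a homogeneous state:
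\[
\Pfl(\lam)=\rho+\tfrac12\rho^2,\qquad\text{where }\lam=\rho e^{\rho}.
\]
It is analytic on $(0,\infty)$. Our first theorem covers all superballs, with cubes as the case $p=\infty$.

\begin{theorem}\label{thm:main}
Let $1\le p\le\infty$ and let $K_d$ be the $\ell_p$ ball of volume one in $\R^d$. The limit $P_p(\lam)=\lim_{d\to\infty}P_{K_d}(\lam)$ exists for every $\lam>0$.
\begin{enumerate}[(i)]
\item If $p\le2$, then $P_p=\Pfl$.
\item If $p>2$, there is $\lam_c(p)\in(0,\infty)$ such that $P_p(\lam)=\Pfl(\lam)$ for $\lam\le\lam_c(p)$ and $P_p(\lam)>\Pfl(\lam)$ for $\lam>\lam_c(p)$. In particular, $P_p$ is not analytic at $\lam_c(p)$.
\end{enumerate}
\end{theorem}

We call this a freezing transition because the local density of $\X$ is asymptotically constant in space below $\lam_c$, and has spatial variations of order one above it; see Theorem~\ref{thm:limit}.

Define the \emph{critical density} $\rho_c(p)$ by $\lam_c=\rho_ce^{\rho_c}$. The pressure is convex in $\log\lam$, so for $\lam=\rho e^\rho<\lam_c$ the density of the model tends to $\rho$. Thus $2^{-d}\rho_c$ is the packing fraction at which the fluid phase ends. For an even probability density $g$ on $\R^d$, let
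\[
\hat g(k)=\int\cos(k\cdot x)\,g(x)\,dx,\qquad \kappa(g)=-\inf_k\hat g(k)\in[0,1].
\]
We write $\kappa(K)$ for $\kappa(\one_K)$. The \emph{Kirkwood density} $1/\kappa$ is the density at which a homogeneous state becomes linearly unstable in the second virial approximation. Let $\psi_p$ be the density on $\R$ proportional to $e^{-|x|^p}$, and let $\psi_\infty$ be uniform on $[-1,1]$.

\begin{theorem}\label{thm:density}
For all $2<p\le\infty$ we have $3\le\rho_c(p)\le1/\kappa(\psi_p)$. For cubes this gives
\[
3\le\rho_c(\infty)\le\Big(-\min_{k>0}\frac{\sin k}{k}\Big)^{-1}=4.6033\ldots
\]
\end{theorem}

The same quantity $\kappa$ decides whether the fluid formula is exact for arbitrary shapes.

\begin{theorem}\label{thm:criterion}
Let $K_d\subset\R^d$ be any symmetric convex bodies of volume one. Then $P_{K_d}(\lam)\to\Pfl(\lam)$ for all $\lam>0$ if and only if $\kappa(K_d)\to0$.
\end{theorem}

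Kirkpatrick also predicted that the transition for cubes is continuous, which corresponds to equality in the upper bound of Theorem~\ref{thm:density}. We do not prove this for cubes. We do prove it for another explicit family of bodies.

\begin{theorem}\label{thm:exact}
For every $0<\alpha\le1/100$ there are symmetric convex bodies $K_d\subset\R^d$ of volume one, with $\kappa(K_d)\to\alpha$, whose pressures converge to a function $P$ with the following properties. Write $\lam=\rho e^\rho$. If $\rho\le1/\alpha$, then $P(\lam)=\Pfl(\lam)$. If $1/\alpha\le\rho\le2/\alpha$, then
\[
c\,(\alpha\rho-1)^2\le P(\lam)-\Pfl(\lam)\le C\,(\alpha\rho-1)^2,
\]
where $c,C>0$ depend only on $\alpha$. Thus there is a second-order transition exactly at the Kirkwood density.
\end{theorem}

In all of these results the volume tends to infinity first and the dimension second. They do not assert a phase transition in any fixed dimension.

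The proofs have three ingredients.
\begin{enumerate}
\item We show that $P_K$ is close to the supremum of a mean-field functional over periodic density profiles (Theorem~\ref{thm:mf}). To do so we write $\log Z_\Lam$ as a maximum over Markov chains that add particles one at a time. The hard core forces the optimal chain to lose entropy at a definite rate, and this loss accounts for the interaction term of the functional.
\item We show that the Fourier transform of a superball is uniformly close to that of a product measure. For product measures the mean-field pressure is monotone in the dimension, and so the limit exists (Theorem~\ref{thm:limit}).
\item We bound the critical density from below by showing that a reverse hypercontractive inequality makes the constant profile a global maximizer (Theorem~\ref{thm:bounds}). For cubes, such an inequality follows from Borell's inequality on the discrete cube by writing each coordinate in balanced ternary.
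\end{enumerate}

\subsection{Previous results}

The functional we use goes back to Kirkwood and Monroe~\cite{KM}. Gates and Penrose~\cite{GP} proved a variational principle of this form for weak long-range potentials. For soft particles, Likos, Lang, Watzlawek and L\"owen~\cite{Likos} proposed the sign of the Fourier transform as a criterion for the formation of cluster crystals.

For hard particles in high dimensions, the functional has been derived by observing that each higher Mayer diagram becomes negligible~\cite{FRW,FP}. In the physics literature Kirkpatrick's transition is accordingly quoted as exact; see, e.g.,~\cite{MRC}, and see~\cite{GM} for simulations of cubes in three dimensions. Estimates on individual diagrams do not control the full series at the densities in question, however, and we know of no earlier mathematical proof that the limiting pressure of hard cubes exists or is singular.

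The strongest rigorous results on the fluid phase use Markov chains. Building on a spectral gap of Kondratiev, Kuna and Ohlerich~\cite{KKO}, G\"obel, Jenssen, Michelen, Pappik, Perkins and Schiller~\cite{GJMPPS} proved uniqueness of the Gibbs measure and analyticity of the pressure for $\lam<1/\kappa(K)$. For spheres this range grows exponentially with $d$, so the absence of a transition when $p=2$ is already known in a stronger form. For cubes the range is $\lam<4.6033\ldots$, which corresponds to densities up to about $1.28$. Theorem~\ref{thm:density} identifies the limiting pressure of cubes up to $\lam=3e^3\approx60$, although it says nothing about uniqueness there.

In the other direction, Jenssen, Joos and Perkins~\cite{JJP} proved lower bounds of fluid type on the density and pressure of hard spheres, and Xie and Ge~\cite{XG} extended their method to superballs. Elkies, Odlyzko and Rush~\cite{EOR} showed that for $p>2$ the densest packings of superballs are exponentially denser than $2^{-d}$. Theorem~\ref{thm:main} shows that the exponent $p=2$ also separates two behaviors of typical packings, already at packing fractions of order $2^{-d}$.

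Mean-field formulas are known for spin systems with weak interactions~\cite{BM,JKR}. For independent sets in sparse hypergraphs, Jenssen, Perkins, Potukuchi and Simkin~\cite{JPPS1,JPPS2} proved Bethe formulas in replica symmetric regimes. Theorem~\ref{thm:mf} treats a hard constraint at every fugacity, including those at which the maximizing profiles are not constant. As in~\cite{JKR}, its proof uses the idea of pinning a small random part of the configuration~\cite{Montanari,RT}. The chain that does the pinning is a continuum version of the negative-fields localization of Chen and Eldan~\cite{CE}, and Lemma~\ref{lem:control} is an instance of the variational representation of Poisson functionals~\cite{BDM}.

\subsection{Future directions}

The first problem left open is to close the gap in Theorem~\ref{thm:density}. By Lemma~\ref{lem:rhc}, Kirkpatrick's full prediction would follow if the uniform measure on the cube satisfied~\eqref{eq:rhc} with $\alpha=\kappa(\psi_\infty)$ in every dimension. It would also be interesting to describe the maximizing profiles above $\lam_c$.

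A harder problem is to show that the transition persists in a fixed large dimension. The error in Theorem~\ref{thm:mf} is proportional to the volume, so the theorem detects order on the scale of a particle but gives no control of long-range order.

\section{The mean-field pressure}

This section introduces the mean-field functional and a class of bodies that contains the superballs. We then state three theorems about them, from which Theorems~\ref{thm:main} and~\ref{thm:density} follow.

\subsection{Hard particles in a finite volume}

For a bounded measurable $\Lam\subset\R^d$ the partition function is
\begin{equation}\label{eq:Z}
Z_\Lam(\lam)=\sum_{m\ge0}\frac{\lam^m}{m!}\int_{\Lam^m}\prod_{i<j}\one_{x_i-x_j\notin K}\,dx_1\cdots dx_m .
\end{equation}
A \emph{packing} is a finite set $Y\subset\Lam$ in which no two distinct points differ by an element of $K$. Its \emph{free set} is $F(Y)=\Lam\setminus(Y+K)$.

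Let $w=\one_K*\one_K$, which is a probability density. The \emph{local density} of $\X$ at $z$ is $N(z)=\sum_{y\in\X}w(z-y)$. Our order parameter is its expected spatial variance,
\[
\cV_\Lam(K,\lam)=\E\bigg[\frac1{|\Lam|}\int_\Lam N^2-\Big(\frac1{|\Lam|}\int_\Lam N\Big)^2\bigg].
\]

\subsection{The functional}

A \emph{kernel} is an even probability density on $\R^d$. A \emph{profile} is a bounded measurable function $r\colon\R^d\to[0,\infty)$ that is periodic under some lattice of full rank. We write $\avg{v}$ for the mean of a periodic function $v$. If $v$ is bounded and has Fourier series $\sum_kv_ke^{ik\cdot x}$, we set
\begin{equation}\label{eq:Q}
Q_g(v)=\avg{v\,(g*v)}=\sum_k\hat g(k)|v_k|^2 .
\end{equation}
Let $s(r)=r+r\log(\lam/r)$, with $s(0)=0$. This function is concave, and its maximum is $s(\lam)=\lam$.

\begin{defn}
The \emph{mean-field pressure} of a kernel $g$ is
\[
M_g(\lam)=\sup_r\cG_g(r),\qquad \cG_g(r)=\avg{s(r)}-\tfrac12Q_g(r),
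\]
where the supremum is over all profiles.
\end{defn}

Replacing $r$ by $\min(r,\lam)$ does not decrease $\cG_g$, so it is enough to consider profiles $r\le\lam$. For these,~\eqref{eq:Q} gives
\begin{equation}\label{eq:lip}
|\cG_g(r)-\cG_{g'}(r)|\le\tfrac12\lam^2\sup_k|\hat g(k)-\hat g'(k)|.
\end{equation}
Both $M_g$ and $\kappa(g)$ are unchanged when $g$ is replaced by a dilate $a^dg(a\,\cdot)$.

Write $\lam=\rho e^\rho$ and let $h(f)=f\log f-f+1\ge0$. Substituting $r=\rho f$ and expanding gives
\begin{equation}\label{eq:expand}
\cG_g(\rho f)=\Pfl(\lam)-\rho\Big(\avg{h(f)}+\frac\rho2\,Q_g(f-1)\Big).
\end{equation}
In particular, $\Pfl$ is the maximum of $\cG_g$ over constant profiles. Since $h''(f)=1/f$, we also have
\begin{equation}\label{eq:hquad}
h(f)\ge\tfrac12e^{-\rho}(f-1)^2\qquad\text{for }0\le f\le e^\rho=\lam/\rho .
\end{equation}

\begin{defn}
Let $\rho_*(g)\in[0,\infty]$ be the supremum of the $\rho\ge0$ such that
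\begin{equation}\label{eq:stable}
-\frac\rho2\,Q_g(f-1)\le\avg{h(f)}\qquad\text{for every profile }f.
\end{equation}
\end{defn}

The set of $\rho$ satisfying~\eqref{eq:stable} is a closed interval containing $0$. So by~\eqref{eq:expand}, $M_g(\lam)=\Pfl(\lam)$ if $\rho\le\rho_*(g)$, and $M_g(\lam)>\Pfl(\lam)$ otherwise.

\subsection{Bodies of product type}

Let $\psi=\psi(0)e^{-V}$ be a log-concave kernel on $\R$, so that $V\colon\R\to[0,\infty]$ is even and convex. For nonzero $x\in\R^d$ put
\begin{equation}\label{eq:norm}
\norm{x}_\psi=\Big(d\int_0^\infty t^{d-1}e^{-\sum_iV(tx_i)}\,dt\Big)^{-1/d}.
\end{equation}
Ball~\cite{Ball} proved that $x\mapsto(\int_0^\infty t^{d-1}\Psi(tx)\,dt)^{-1/d}$ is a norm for every even log-concave density $\Psi$ on $\R^d$. Hence~\eqref{eq:norm} defines a norm. Let $K_d(\psi)$ be its unit ball, dilated to have volume one. If $\psi=\psi_p$, the norm is a multiple of the $\ell_p$ norm, so $K_d(\psi_p)$ is the $\ell_p$ ball of volume one. We define
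\[
\rho_c(\psi)=\inf_{d\ge1}\rho_*(\psi^{\otimes d}).
\]

\subsection{New results}

Our first result says that the mean-field pressure is accurate uniformly over all shapes.

\begin{theorem}\label{thm:mf}
For every $\lam>0$ there is $C=C(\lam)$ such that, for all $d$ and all symmetric convex bodies $K\subset\R^d$ of volume one,
\[
|P_K(\lam)-M_K(\lam)|\le C\,(16/27)^{d/10}.
\]
\end{theorem}

For bodies of product type this yields a limiting pressure and an order parameter.

\begin{theorem}\label{thm:limit}
Let $\psi$ be a log-concave kernel on $\R$, let $K_d=K_d(\psi)$, and let $\lam=\rho e^\rho>0$. As $d\to\infty$ we have $\kappa(K_d)\to\kappa(\psi)$ and
\[
P_{K_d}(\lam)\to P_\psi(\lam):=\sup_{m\ge1}M_{\psi^{\otimes m}}(\lam).
\]
The limit equals $\Pfl(\lam)$ if $\rho\le\rho_c(\psi)$, and is strictly larger otherwise. Moreover,
\begin{align*}
\lim_{d\to\infty}\limsup_{L\to\infty}\cV_{[0,L]^d}(K_d,\lam)&=0\qquad\text{if }\rho<\rho_c(\psi),\\
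\liminf_{d\to\infty}\liminf_{L\to\infty}\cV_{[0,L]^d}(K_d,\lam)&>0\qquad\text{if }\rho>\rho_c(\psi).
\end{align*}
\end{theorem}

The third result bounds $\rho_c(\psi)$. It also shows that the pressure of the frozen phase grows at least like a power of $\lam$, whereas $\Pfl(\lam)\sim\frac12\log^2\lam$.

\begin{theorem}\label{thm:bounds}
Let $\psi$ be a log-concave kernel on $\R$ and let $\kappa=\kappa(\psi)$. If $\kappa=0$, then $\rho_c(\psi)=\infty$. If $\kappa>0$, then $3\le\rho_c(\psi)\le1/\kappa$, and $P_\psi(\lam)\ge\frac14\lam^{\kappa/2}$ for all $\lam\ge1$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:density}]
For $p\le2$ the function $e^{-|x|^p}$ is the characteristic function of a stable law, so $\kappa(\psi_p)=0$. For $2<p\le\infty$ we have $\kappa(\psi_p)>0$. Indeed, $\hat\psi_\infty(k)=(\sin k)/k$. For finite $p>2$, if $\hat\psi_p\ge0$ then $e^{-|x|^p}$ would be a nonconstant characteristic function with vanishing second derivative at $0$, which is impossible. Now apply Theorems~\ref{thm:limit} and~\ref{thm:bounds}. The function $P_p-\Pfl$ vanishes to the left of $\lam_c$ and is positive to the right, so $P_p$ is not analytic there.
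\end{proof}

Theorems~\ref{thm:mf} and~\ref{thm:limit} are proved in Sections~\ref{sec:chain} and~\ref{sec:limit}. Theorems~\ref{thm:bounds}, \ref{thm:criterion} and~\ref{thm:exact} are proved in Section~\ref{sec:density}.

\subsection{Notation and conventions}

In subscripts, $K$ stands for the kernel $\one_K$. We write $(\cdot,\cdot)$ and $\norm{\cdot}$ for the inner product and norm of $L^2(\R^d)$, and functions on $\Lam$ are extended by zero. The operator $Tv=\one_K*v$ is a self-adjoint contraction of $L^2(\R^d)$, and $T^2v=w*v$. The small parameter in our estimates is
\[
\gamma=\norm{w}^2 .
\]
Beckner's inequality~\cite{Beckner} states that the Fourier transform with phase $e^{-2\pi ik\cdot x}$ maps $L^{4/3}(\R^d)$ to $L^4(\R^d)$ with norm $((4/3)^{3/4}/4^{1/4})^{d/2}$. Applying this to $\one_K$ and using Plancherel's theorem gives
\begin{equation}\label{eq:gamma}
\gamma\le(16/27)^{d/2}.
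\end{equation}
In Sections~\ref{sec:chain} and~\ref{sec:limit}, $C$ denotes a constant that depends only on $\lam$ and may change from line to line.

\section{Birth chains for the hard particle model}\label{sec:chain}

In this section we prove Theorem~\ref{thm:mf}. Fix $K$, $\lam$ and a bounded measurable set $\Lam$ of volume $n$. For measurable $r\colon\Lam\to[0,\lam]$ put
\[
\cG^\Lam(r)=\int_\Lam s(r)-\tfrac12(r,Tr).
\]
We will compare $\log Z_\Lam(\lam)$ with $\sup_r\cG^\Lam(r)$.

\subsection{Birth chains}

A \emph{birth chain} is a Markov process $(X_t)_{0\le t\le1}$ on packings that starts from $X_0=\emptyset$ and, in state $Y$ at time $t$, adds a point in $dx$ at rate $b_t(x,Y)\,dx$. The rates are assumed to be bounded and measurable, and to vanish for $x\notin F(Y)$. We abbreviate $b_t(x,X_t)$ to $b_t(x)$. The \emph{drift} of a function $G_t(Y)$ is
\[
\partial_tG_t(Y)+\int b_t(y,Y)\big(G_t(Y\cup\{y\})-G_t(Y)\big)\,dy .
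\]
When $G_t$ and $\partial_tG_t$ are bounded, as they will be below, Dynkin's formula says that $\E G_t(X_t)-G_0(\emptyset)$ is the time integral of the expected drift.

One birth chain comes from the model itself. Give the points of $\X$ independent uniform labels in $[0,1]$. Let $X_t$ consist of the points with label at most $t$, and let $\cF_t$ be the history up to time $t$. Given $\cF_t$, the remaining points form a hard particle model on $F(X_t)$ at fugacity $(1-t)\lam$. Set
\[
Z_t(Y)=Z_{F(Y)}\big((1-t)\lam\big),\qquad r_t(x,Y)=\lam\,\frac{Z_t(Y\cup\{x\})}{Z_t(Y)}\quad\text{for }x\in F(Y),
\]
and $r_t(x,Y)=0$ for other $x$. On $F(Y)$ we have $\lam e^{-\lam}\le r_t\le\lam$. Differentiating~\eqref{eq:Z} gives
\begin{equation}\label{eq:dZ}
\partial_t\log Z_t(Y)=-\int r_t(y,Y)\,dy .
\end{equation}
Given $\cF_t$ and $X_t=Y$, the next point arrives at position $x$ and time $t'$ with density
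\[
\lam\,\frac{Z_{t'}(Y\cup\{x\})}{Z_t(Y)}=r_{t'}(x,Y)\exp\Big(-\int_t^{t'}\!\!\int r_u(y,Y)\,dy\,du\Big).
\]
So $(X_t)$ is the birth chain with rates $r_t$. We call it the \emph{Gibbs chain}. The ratio defining $r_t$ is the probability that the remaining points avoid $x+K$. Hence
\begin{equation}\label{eq:mart}
r_t(x)=\lam\Pr[x\in F(\X)\mid\cF_t],
\end{equation}
and $r_t(x)$ is a martingale for the Gibbs chain.

\begin{lemma}\label{lem:control}
For every birth chain,
\[
\E\int_0^1\!\!\int_\Lam s(b_t(x))\,dx\,dt\le\log Z_\Lam(\lam),
\]
and equality holds for the Gibbs chain.
\end{lemma}

\begin{proof}
We have $Z_0(\emptyset)=Z_\Lam(\lam)$ and $Z_1\equiv1$. Dynkin's formula for $\log Z_t(Y)$ and~\eqref{eq:dZ} give
\[
\log Z_\Lam(\lam)=\E\int_0^1\!\!\int_{F(X_t)}\Big(r_t+b_t\log\frac\lam{r_t}\Big)\,dx\,dt ,
\]
where $r_t$ and $b_t$ are both evaluated at $(x,X_t)$. The integrand equals $s(b_t)+r_t\,h(b_t/r_t)$. Since $h\ge0$ and $h(1)=0$, both claims follow.
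\end{proof}

\subsection{The upper bound}

Here $(X_t)$ is the Gibbs chain. Define
\[
A(t)=\E\int_\Lam s(r_t),\qquad B(t)=\E\,(r_t,Tr_t).
\]
Then $0\le A\le\lam n$ and $0\le B\le\lam^2n$. The next two lemmas show that $A$ decreases at rate at least $B$, and that $B$ is almost constant after a short initial time.

\begin{lemma}\label{lem:loss}
For $0\le t\le t'\le1$ we have $A(t')\le A(t)-\int_t^{t'}B(u)\,du$.
\end{lemma}

\begin{proof}
Fix a packing $Y$ and $x\in F(Y)$. Write $r=r_t(x,Y)$, and $r^y=r_t(x,Y\cup\{y\})$ for $y\in F(Y)$. From the definition of the rates, $r\cdot r_t(y,Y\cup\{x\})=r_t(y,Y)\,r^y$. Together with~\eqref{eq:dZ} this gives
\[
\partial_tr=-\int r_t(y,Y)(r^y-r)\,dy .
\]
The drift of $s(r_t(x,Y))$ is therefore
\[
\int r_t(y,Y)\big[s(r^y)-s(r)-s'(r)(r^y-r)\big]\,dy .
\]
The bracket is nonpositive because $s$ is concave. If $y\in x+K$ then $r^y=0$, and the bracket equals $rs'(r)-s(r)=-r$. So the drift is at most $-r_t(x)\,Tr_t(x)$. This also holds for $x\notin F(Y)$, where both sides vanish. Integrating over $x$ and taking expectations proves the lemma.
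\end{proof}

\begin{lemma}\label{lem:pin}
For $0<\delta\le t\le1$,
\begin{align}
\E\norm{N-T^2r_1}^2&\le C\gamma n,\label{eq:pin0}\\
\E\norm{T^2(r_t-r_\delta)}^2&\le C\gamma n/\delta,\label{eq:pin1}\\
|B(t)-B(\delta)|&\le C(\gamma/\delta)^{1/4}n.\label{eq:pin2}
\end{align}
\end{lemma}

\begin{proof}
Recall that $r_1=\lam\one_{F(\X)}$. For a bounded function $\varphi$, let
\[
S=\sum_{y\in X_\delta}\varphi(y),\qquad I=\delta\int\varphi\,r_1,\qquad D=\delta^2\,\E\iint_{x-y\notin K}\varphi(x)\varphi(y)r_1(x)r_1(y)\,dx\,dy .
\]
The Mecke formula for the underlying Poisson process gives $\E S^2=\delta\,\E\int\varphi^2r_1+D$ and $\E SI=D$. Also $\E I^2=D+\delta^2\,\E(\varphi r_1,T(\varphi r_1))$. Hence
\[
\E(S-I)^2=\delta\,\E\int\varphi^2r_1+\delta^2\,\E\big(\varphi r_1,T(\varphi r_1)\big)\le\delta(\lam+\lam^2)\int_\Lam\varphi^2 .
\]
Take $\varphi=w(z-\cdot)$, divide by $\delta^2$, and integrate over $z\in\R^d$. The result is
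\[
\E\Big\|\frac1\delta\sum_{y\in X_\delta}w(\cdot-y)-T^2r_1\Big\|^2\le\frac{(\lam+\lam^2)\gamma n}{\delta}.
\]
The case $\delta=1$ is~\eqref{eq:pin0}.

The sum over $X_\delta$ is $\cF_\delta$-measurable. By~\eqref{eq:mart}, $T^2r_\delta$ is the best $\cF_\delta$-measurable approximation to $T^2r_1$ in mean square, so the same bound holds for $\E\norm{T^2(r_1-r_\delta)}^2$. Martingale increments are orthogonal, and~\eqref{eq:pin1} follows.

Finally let $v=r_t-r_\delta$. Then $(r_t,Tr_t)-(r_\delta,Tr_\delta)=(r_t+r_\delta,Tv)$, and
\[
|(r_t+r_\delta,Tv)|\le2\lam\sqrt n\,\norm{Tv},\qquad \norm{Tv}^2=(v,T^2v)\le\lam\sqrt n\,\norm{T^2v}.
\]
Now~\eqref{eq:pin2} follows from~\eqref{eq:pin1} and Jensen's inequality.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $\delta=\gamma^{1/5}$. Then $\log Z_\Lam(\lam)\le\E\,\cG^\Lam(r_\delta)+C\delta n$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:control} and~\ref{lem:loss},
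\[
\log Z_\Lam(\lam)=\int_0^1A(t)\,dt\le\delta\lam n+(1-\delta)A(\delta)-\int_\delta^1(1-t)B(t)\,dt .
\]
Since $(\gamma/\delta)^{1/4}=\delta$, the bound~\eqref{eq:pin2} shows that the right side is at most $A(\delta)-\frac12B(\delta)+C\delta n$.
\end{proof}

\subsection{The lower bound}

For the lower bound we construct a chain whose mean rate stays close to a prescribed function. Its rates increase in time to compensate for the expected loss of free volume.

\begin{lemma}\label{lem:lower}
For every measurable $r\colon\Lam\to[0,\lam]$ we have $\log Z_\Lam(\lam)\ge\cG^\Lam(r)-C\sqrt\gamma\,n$.
\end{lemma}

\begin{proof}
Consider the birth chain with rates
\[
b_t(x,Y)=r(x)\,e^{t\,Tr(x)}\,\one_{x\in F(Y)} .
\]
They are at most $R=\lam e^\lam$, and $b_0=r$. Let $v_t=T(b_t-r)$, so that $v_0=0$.

Between births, $b_t(x)$ grows at relative rate $Tr(x)$. It drops to zero when a point is born in $x+K$, which happens at rate $Tb_t(x)$. So the drift of $b_t(x)$ is $-b_t(x)v_t(x)$. A birth at $y$ changes $v_t$ by $-T(b_t\one_{y+K})$, which is at most $R\,w(\cdot-y)$ in absolute value. The drift of $\norm{v_t}^2$ is therefore
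\[
-2\big(v_t,T(b_tv_t)\big)+\int b_t(y)\,\norm{T(b_t\one_{y+K})}^2\,dy\le2R\norm{v_t}^2+R^3\gamma n .
\]
Gronwall's inequality gives $\E\norm{v_t}^2\le C\gamma n$ for $0\le t\le1$.

Where $r>0$ we have $s(b_t)=b_t\,(1+\log(\lam/r)-t\,Tr)$, and the second factor is deterministic. It follows that the drift of $\int s(b_t)$ is
\[
-\big(v_t,s(b_t)\big)-(b_t,Tr)=-(r,Tr)-\big(v_t,\,s(b_t)+r\big).
\]
The function $s(b_t)+r$ is supported in $\Lam$ and bounded by $C$, so the last term has expectation at most $C\sqrt\gamma\,n$ in absolute value. Hence
\[
\E\int s(b_t)\ge\int s(r)-t\,(r,Tr)-C\sqrt\gamma\,n .
\]
Integrate over $t\in[0,1]$ and apply Lemma~\ref{lem:control}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mf}]
Let $\Lam=[0,L]^d$ and $m_L=\sup_r\cG^\Lam(r)$. Lemmas~\ref{lem:upper} and~\ref{lem:lower} give
\[
|\log Z_\Lam(\lam)-m_L|\le C\gamma^{1/5}L^d .
\]
By~\eqref{eq:gamma} it remains to show that $m_L/L^d\to M_K(\lam)$. Restricting a profile $r\le\lam$ to $\Lam$ shows that $\liminf m_L/L^d\ge\cG_K(r)$, and hence that $\liminf m_L/L^d\ge M_K(\lam)$. Conversely, repeat a function on $\Lam$ with period $L'=L+\operatorname{diam}K$ in each coordinate. Different copies do not interact, so $m_L\le(L')^dM_K(\lam)$.
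\end{proof}

\section{The limit of infinite dimension}\label{sec:limit}

In this section we prove Theorem~\ref{thm:limit}. By~\eqref{eq:lip}, the mean-field pressure depends continuously on the Fourier transform of the kernel. So we only need to compare $K_d(\psi)$ with a product measure through one-dimensional marginals.

\begin{lemma}\label{lem:fourier}
Let $\psi$ be a log-concave kernel on $\R$. There are dilates of $K_d(\psi)$ whose uniform densities $g_d$ satisfy
\[
\lim_{d\to\infty}\ \sup_{k\in\R^d}\Big|\hat g_d(k)-\prod_{i=1}^d\hat\psi(k_i)\Big|=0 .
\]
\end{lemma}

\begin{proof}
Let $\xi_1,\xi_2,\dots$ be independent with density $\psi$, and write $\xi=(\xi_1,\dots,\xi_d)$. By~\eqref{eq:norm}, the direction $\theta$ of $\xi$ has density proportional to $\norm{\theta}_\psi^{-d}$ on the sphere. This is also the law of the direction of a uniform point in the unit ball of $\norm{\cdot}_\psi$. So if $\omega$ is an independent uniform variable in $[0,1]$, then $\omega^{1/d}\xi/\norm{\xi}_\psi$ is uniform in that ball.

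We first show that $\norm{\xi}_\psi$ converges. For $t\ge0$ let
\[
v(t)=\E V(t\xi_1),\qquad v_d(t)=\frac1d\sum_{i=1}^dV(t\xi_i),\qquad a=\sup_{t>0}te^{-v(t)} .
\]
The functions $v$ and $v_d$ are nonnegative and nondecreasing, and $v_d(t)\to v(t)\in[0,\infty]$ almost surely for each $t$. We have $v(1)<\infty$, and $V(x)\ge c_1|x|-c_2$ for some $c_1,c_2>0$. Hence $0<a<\infty$. For all $t,\eps>0$, monotonicity gives
\[
\big(te^{-v_d(t)}\big)^d\le\norm{\xi}_\psi^{-d}\le\sum_{j\ge0}\big((j+1)\eps\,e^{-v_d(j\eps)}\big)^d .
\]
Almost surely, for all large $d$ and all $t$ we have $v_d(t)\ge\frac12c_1t\,\E|\xi_1|-c_2$. So there is an index $j_0$, independent of $d$, beyond which the terms of the sum add up to at most $a^d$. The $d$-th root of each earlier term converges to a limit that is at most $a+\eps$. Since $t$ and $\eps$ are arbitrary, $1/\norm{\xi}_\psi\to a$ almost surely.

Let $g_d$ be the density of $R\xi$, where $R=\omega^{1/d}/(a\norm{\xi}_\psi)$. It is uniform on a dilate of $K_d(\psi)$. Since $R\to1$, there are $\eps_d\to0$ with $\Pr[|\log R|>\eps_d]\le\eps_d$.

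Fix $k\ne0$. The variables $S=k\cdot\xi$ and $RS$ have even log-concave densities $f_1$ and $f_2$. These are nonincreasing on $(0,\infty)$, so $f_i(t)\le1/(2|t|)$. At a point $t>0$, the two distribution functions differ by at most
\[
\eps_d+\Pr[te^{-\eps_d}\le S\le te^{\eps_d}]\le2\eps_d,
\]
and the same bound holds for $t\le0$ by symmetry. For $u>0$, integration by parts gives
\[
\Big|\int_{-u}^u(f_1-f_2)(t)\cos t\,dt\Big|\le4\eps_d(1+u),\qquad \Big|\int_u^\infty f_i(t)\cos t\,dt\Big|\le2f_i(u)\le\frac1u .
\]
Thus $|\E\cos S-\E\cos(RS)|\le4\eps_d(1+u)+4/u$. With $u=\eps_d^{-1/2}$ this tends to zero uniformly in $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
A negative product of numbers in $[-\kappa(\psi),1]$ is at least $-\kappa(\psi)$. Hence $\kappa(\psi^{\otimes d})=\kappa(\psi)$, and Lemma~\ref{lem:fourier} gives $\kappa(K_d)\to\kappa(\psi)$.

By Theorem~\ref{thm:mf}, Lemma~\ref{lem:fourier} and~\eqref{eq:lip}, we have $P_{K_d}(\lam)-M_{\psi^{\otimes d}}(\lam)\to0$. The sequence $M_{\psi^{\otimes d}}(\lam)$ is bounded by $\lam$. It is nondecreasing, because a profile on $\R^d$ can be viewed as a profile on $\R^{d+1}$ that does not depend on the last coordinate. So $P_{K_d}(\lam)\to P_\psi(\lam)\ge\Pfl(\lam)$. Equality holds if and only if $\rho\le\rho_*(\psi^{\otimes d})$ for all $d$, that is, if and only if $\rho\le\rho_c(\psi)$.

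We turn to the order parameter. Write $o(1)$ for a quantity that vanishes as $L\to\infty$ and then $d\to\infty$. Take $K=K_d$ and $\Lam=[0,L]^d$, and let $r$ be the $L\Z^d$-periodic extension of the random function $r_\delta$ from Lemma~\ref{lem:upper}. Put $v=r-\avg{r}$. As $0\le r\le\lam$, the boundary of $\Lam$ contributes $o(1)$ to every average below. Lemma~\ref{lem:upper} gives
\begin{equation}\label{eq:nearmax}
\E\,\cG_K(r)\ge P_\psi(\lam)-o(1).
\end{equation}
By~\eqref{eq:pin0} and~\eqref{eq:pin1} we have $\E\norm{N-T^2r_\delta}^2\le C\gamma^{4/5}L^d$, and so
\begin{equation}\label{eq:V}
\cV_\Lam(K,\lam)=\E\avg{(T^2v)^2}+o(1).
\end{equation}

Suppose that $\rho<\rho_c(\psi)$, and fix $\rho'$ with $\rho<\rho'<\rho_c(\psi)$. Up to an error $o(1)$, we may replace $\one_K$ in $\cG_K(r)$ by a dilate of $\psi^{\otimes d}$. Then~\eqref{eq:expand}, together with~\eqref{eq:stable} at $\rho'$, gives
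\[
\cG_K(r)\le\Pfl(\lam)-\rho\,(1-\rho/\rho')\avg{h(r/\rho)}+o(1).
\]
By~\eqref{eq:nearmax} and~\eqref{eq:hquad}, $\E\avg{(r-\rho)^2}=o(1)$. Since $\avg{(T^2v)^2}\le\avg{v^2}\le\avg{(r-\rho)^2}$, we get $\cV_\Lam=o(1)$ from~\eqref{eq:V}.

Suppose instead that $\rho>\rho_c(\psi)$. By Jensen's inequality, and then H\"older's inequality in~\eqref{eq:Q},
\[
\cG_K(r)\le s(\avg r)-\tfrac12\avg{r}^2-\tfrac12Q_K(v)\le\Pfl(\lam)+\tfrac12\avg{v^2}^{3/4}\avg{(T^2v)^2}^{1/4}.
\]
Taking expectations and using~\eqref{eq:nearmax} and~\eqref{eq:V} gives
\[
\tfrac12\lam^{3/2}\,\cV_\Lam^{1/4}\ge P_\psi(\lam)-\Pfl(\lam)-o(1).
\]
As $P_\psi(\lam)>\Pfl(\lam)$, this proves the last claim.
\end{proof}

\section{Bounds on the critical density}\label{sec:density}

It remains to estimate $\rho_*(g)$. We begin with what can be read off from the Fourier transform. Throughout this section $\lam=\rho e^\rho$.

\subsection{Spectral bounds}

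\begin{lemma}\label{lem:spectral}
Let $g$ be a kernel and $\kappa=\kappa(g)$. If $\lam\kappa\le1$, then $M_g(\lam)=\Pfl(\lam)$. For all $\lam>0$ and $0\le a\le1$,
\begin{equation}\label{eq:kirkwood}
M_g(\lam)-\Pfl(\lam)\ge\frac\rho4\big((\kappa\rho-1)a^2-a^4\big).
\end{equation}
In particular, $\rho_*(g)\le1/\kappa$.
\end{lemma}

\begin{proof}
For the first claim it is enough to consider $f\le e^\rho$ in~\eqref{eq:expand}. By~\eqref{eq:Q} and~\eqref{eq:hquad},
\[
\avg{h(f)}+\frac\rho2\,Q_g(f-1)\ge\tfrac12(e^{-\rho}-\kappa\rho)\avg{(f-1)^2}\ge0 .
\]
For the second claim take $f=1+a\cos(k\cdot x)$ with $k\ne0$. Then $Q_g(f-1)=\frac12a^2\hat g(k)$. The series $h(1+u)=\sum_{m\ge2}\frac{(-u)^m}{m(m-1)}$ gives
\begin{equation}\label{eq:hcos}
\avg{h(f)}\le\tfrac14(a^2+a^4).
\end{equation}
Insert these into~\eqref{eq:expand} and take the supremum over $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
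By Theorem~\ref{thm:mf} we may replace $P_{K_d}$ by $M_{K_d}$. If $\kappa(K_d)\to0$, then for each $\lam$ we have $M_{K_d}(\lam)=\Pfl(\lam)$ for all large $d$. Otherwise $\kappa(K_d)\ge\kappa_0>0$ along a subsequence. Taking $\rho=2/\kappa_0$ and $a^2=1/2$ in~\eqref{eq:kirkwood} gives $M_{K_d}(\lam)\ge\Pfl(\lam)+\rho/16$ along that subsequence.
\end{proof}

\subsection{Reverse hypercontractivity}

The two parts of Lemma~\ref{lem:spectral} are far apart, since one compares $1/\kappa$ with the fugacity and the other with the density. To narrow the gap we use a nonlinear strengthening of the bound $\kappa(g)\le\alpha$. For $0<\alpha<1$, consider the inequality
\begin{equation}\label{eq:rhc}
Q_g(\phi)\ge\avg{\phi^{1-\alpha}}^{2/(1-\alpha)}\qquad\text{for every profile }\phi .
\end{equation}

\begin{lemma}\label{lem:rhc}
If $g$ satisfies~\eqref{eq:rhc}, then $\rho_*(g)\ge1/\alpha$. Moreover, there is $C_\alpha$, depending only on $\alpha$, such that
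\[
M_g(\lam)-\Pfl(\lam)\le C_\alpha(\alpha\rho-1)^2\qquad\text{for }1/\alpha\le\rho\le2/\alpha .
\]
\end{lemma}

\begin{proof}
Given a profile $f$, we apply~\eqref{eq:rhc} to the shifted profile $\phi=(f+\alpha)/(1+\alpha)$. Let $q=1-\alpha$. Since $x^{2/q}\ge1+\frac2q(x-1)$ for $x\ge0$,
\[
1+2\avg{\phi-1}+\frac{Q_g(f-1)}{(1+\alpha)^2}=Q_g(\phi)\ge1+\frac2q\avg{\phi^q-1}.
\]
Rearranging gives
\begin{equation}\label{eq:H}
-Q_g(f-1)\le2\alpha\avg{H(f)},\qquad H(f)=\frac{(1+\alpha)^2}{\alpha}\Big(\phi-1-\frac{\phi^q-1}{q}\Big).
\end{equation}
We have $H(1)=H'(1)=0$ and $H''(f)=\phi^{-1-\alpha}$. By Bernoulli's inequality,
\[
\phi^{1+\alpha}\ge1+(1+\alpha)(\phi-1)=f .
\]
So $H''\le h''$, and hence $H\le h$. With~\eqref{eq:H} this proves~\eqref{eq:stable} for $\rho=1/\alpha$.

Now let $1/\alpha\le\rho\le2/\alpha$. We may assume $f\le e^{2/\alpha}$. On this range Taylor's theorem bounds $\phi^{1+\alpha}-f$, and hence $h''-H''$, from below by a positive multiple of $(f-1)^2$. Therefore $h-H\ge c_\alpha(f-1)^4$ for some $c_\alpha>0$. Also $H\le h\le(f-1)^2$. By~\eqref{eq:expand} and~\eqref{eq:H},
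\[
\cG_g(\rho f)-\Pfl(\lam)\le\rho\avg{(\alpha\rho-1)(f-1)^2-c_\alpha(f-1)^4}\le\frac{\rho\,(\alpha\rho-1)^2}{4c_\alpha}.\qedhere
\]
\end{proof}

We will verify~\eqref{eq:rhc} by writing $g$ as the density of a difference of two correlated variables.

\begin{defn}
A pair $(U,U')$ of identically distributed random elements is an \emph{$\alpha$-pair} if, with $q=1-\alpha$,
\[
\E[\phi_1(U)\phi_2(U')]\ge\big(\E\phi_1(U)^q\big)^{1/q}\big(\E\phi_2(U)^q\big)^{1/q}
\]
for all bounded measurable $\phi_1,\phi_2\ge0$.
\end{defn}

The image of an $\alpha$-pair under a measurable map is an $\alpha$-pair. If $(U_j,U_j')$ are finitely many independent $\alpha$-pairs, then $((U_j)_j,(U_j')_j)$ is an $\alpha$-pair, as one sees by integrating out one index at a time. The same holds for countably many pairs, by approximating $\phi_1$ and $\phi_2$ in $L^1$ by functions of finitely many coordinates.

Borell's reverse hypercontractive inequality~\cite{Borell}, in the two-function form of~\cite{MORSS}, states that uniform signs $\sigma,\sigma'\in\{\pm1\}$ with $\E\sigma\sigma'=\alpha$ form an $\alpha$-pair. Replacing $\sigma'$ by $-\sigma'$ shows that this is also true when $\E\sigma\sigma'=-\alpha$.

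\begin{lemma}\label{lem:pair}
If $(U,U')$ is an $\alpha$-pair in $\R^d$ and the kernel $g$ is the density of $U'-U$, then $g$ satisfies~\eqref{eq:rhc}.
\end{lemma}

\begin{proof}
Let $q=1-\alpha$. The definition of an $\alpha$-pair and Jensen's inequality give
\[
Q_g(\phi)=\avg{\E[\phi(\cdot+U)\,\phi(\cdot+U')]}\ge\avg{\big(\E\phi(\cdot+U)^q\big)^{2/q}}\ge\avg{\phi^q}^{2/q}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ternary}
For every log-concave kernel $\psi$ on $\R$ and every $d$, the kernel $\psi^{\otimes d}$ satisfies~\eqref{eq:rhc} with $\alpha=1/3$.
\end{lemma}

\begin{proof}
Let $(\sigma_j,\sigma_j')_{j\ge1}$ be independent pairs of uniform signs with $\E\sigma_j\sigma_j'=-1/3$. Then $(\sigma_j'-\sigma_j)/2$ is uniform on $\{-1,0,1\}$. The variables
\[
U=\frac12\sum_{j\ge1}3^{-j}\sigma_j,\qquad U'=\frac12\sum_{j\ge1}3^{-j}\sigma_j'
\]
form a $\frac13$-pair. Their difference has independent uniform digits in balanced ternary, so it is uniform on $[-\frac12,\frac12]$. Taking independent rescaled copies in the $d$ coordinates, Lemma~\ref{lem:pair} gives~\eqref{eq:rhc} for the uniform density on any centered axis-parallel box.

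As $\psi$ is even and nonincreasing on $(0,\infty)$, it is a mixture of uniform densities on centered intervals. So $\psi^{\otimes d}$ is a mixture of uniform densities on centered boxes. The left side of~\eqref{eq:rhc} is linear in $g$ and the right side does not depend on $g$, so the inequality passes to mixtures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
Recall that $\kappa(\psi^{\otimes d})=\kappa$ for all $d$. Lemma~\ref{lem:spectral} gives $\rho_c(\psi)=\infty$ if $\kappa=0$, and $\rho_c(\psi)\le1/\kappa$ otherwise. Lemmas~\ref{lem:rhc} and~\ref{lem:ternary} give $\rho_c(\psi)\ge3$.

For the growth estimate, choose $k$ with $\hat\psi(k)=-\kappa$ and let $f=1+\cos kx$. Define $\eta$ and $\tau$ by
\[
e^{-\eta}=Q_\psi(f)=1-\kappa/2,\qquad \tau=\avg{f\log f}=\avg{h(f)} .
\]
Then $\eta\ge\kappa/2$, and $\tau\le1/2$ by~\eqref{eq:hcos}. Let $m=\lfloor(\log\lam)/(\eta+\tau)\rfloor$ and $r(x)=e^{m\eta}f(x_1)\cdots f(x_m)$. For $d>m$,
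\[
\cG_{\psi^{\otimes d}}(r)=e^{m\eta}\big(\tfrac12+\log\lam-m(\eta+\tau)\big)\ge\tfrac12e^{-\eta}\lam^{\eta/(\eta+\tau)}\ge\tfrac14\lam^{\kappa/2}.\qedhere
\]
\end{proof}

\subsection{An exactly located transition}

The upper and lower bounds on $\rho_c$ meet when $\psi$ comes from an $\alpha$-pair and $\hat\psi$ takes the value $-\alpha$. The Poisson kernel of the circle provides an example. Let
\[
J_\alpha(x)=\frac{1-\alpha^2}{1+2\alpha\cos2\pi x+\alpha^2}=\sum_{m\in\Z}(-\alpha)^{|m|}e^{2\pi imx}.
\]
The next lemma is a known consequence of a log-Sobolev inequality; see~\cite{BJ,MOS} for this implication. We include the short argument.

\begin{lemma}\label{lem:poisson}
If $(U,U')$ has density $J_\alpha(u'-u)$ on $[0,1)^2$, then it is an $\alpha$-pair.
\end{lemma}

\begin{proof}
Identify $[0,1)$ with $\R/\Z$. By approximation we may take $\phi_2=\phi$ to be smooth and positive. Let $\phi^{(t)}$ be obtained by multiplying the $m$-th Fourier coefficient of $\phi$ by $e^{-|m|t}$. The Dirichlet form of this semigroup is
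\[
\cE(u,v)=\iint\frac{(u(x)-u(y))(v(x)-v(y))}{4\sin^2\pi(x-y)}\,dx\,dy .
\]
Weissler~\cite{Weissler} proved that $\Ent(u^2)\le2\cE(u,u)$, where $\Ent(v)=\int v\log(v/\int v)$.

Let $q=q(t)=1-\alpha e^{2t}$ and $u=\phi^{(t)}$. Write $\norm{u}_q=(\int u^q)^{1/q}$, extended continuously to $q=0$. When $q\ne0$,
\begin{align*}
\Big(\int u^q\Big)\frac{d}{dt}\log\norm{u}_q&=-\frac{2(1-q)}{q^2}\Ent(u^q)-\cE(u^{q-1},u)\\
&\ge-\frac{4(1-q)}{q^2}\cE(u^{q/2},u^{q/2})-\cE(u^{q-1},u).
\end{align*}
The last expression is nonnegative, because for $a,b>0$ the Cauchy--Schwarz inequality gives
\[
\frac4{q^2}\big(a^{q/2}-b^{q/2}\big)^2=\Big(\int_b^ax^{q/2-1}dx\Big)^2\le\frac{(a-b)(b^{q-1}-a^{q-1})}{1-q}.
\]
At $t=\log(1/\alpha)$ we conclude that $\norm{\phi^{(t)}}_{1-1/\alpha}\ge\norm{\phi}_{1-\alpha}$. For this $t$ we also have $\E[\phi(U')\mid U]=\phi^{(t)}(U+\frac12)$. The exponents $1-\alpha$ and $1-1/\alpha$ are conjugate, so the reverse H\"older inequality completes the proof.
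\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
For the pair in Lemma~\ref{lem:poisson}, the real variable $U'-U$ has density
\[
\psi(x)=(1-|x|)_+\,J_\alpha(x).
\]
We check that $\psi$ is log-concave. The function $\log(1-|x|)+x^2/2$ is concave on $(-1,1)$. Also,
\[
\log J_\alpha(x)=\log(1-\alpha^2)+2\sum_{m\ge1}\frac{(-\alpha)^m}{m}\cos2\pi mx ,
\]
so $(\log J_\alpha)''\le8\pi^2\alpha/(1-\alpha)^2<1$ for $\alpha\le1/100$.

Take $K_d=K_d(\psi)$ and $P=P_\psi$. By Lemmas~\ref{lem:poisson} and~\ref{lem:pair}, every $\psi^{\otimes d}$ satisfies~\eqref{eq:rhc}. Moreover $\hat\psi(2\pi)=\E\cos2\pi(U'-U)=-\alpha$. Lemmas~\ref{lem:rhc} and~\ref{lem:spectral} therefore give
\[
1/\alpha\le\rho_c(\psi)\le1/\kappa(\psi)\le1/\alpha .
\]
By Theorem~\ref{thm:limit}, $\kappa(K_d)\to\alpha$, the pressures converge to $P$, and $P=\Pfl$ for $\rho\le1/\alpha$. For $1/\alpha\le\rho\le2/\alpha$, the upper bound on $P-\Pfl$ follows from Lemma~\ref{lem:rhc}, whose constant does not depend on $d$. The lower bound is~\eqref{eq:kirkwood} with $a^2=(\alpha\rho-1)/2$.
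\end{proof}

\begin{thebibliography}{99}

\bibitem{Ball} K. Ball, Logarithmically concave functions and sections of convex sets in $\R^n$, \emph{Studia Math.} 88 (1988).

\bibitem{BM} A. Basak and S. Mukherjee, Universality of the mean-field for the Potts model, \emph{Probab. Theory Related Fields} 168 (2017).

\bibitem{Beckner} W. Beckner, Inequalities in Fourier analysis, \emph{Ann. of Math.} 102 (1975).

\bibitem{Borell} C. Borell, Positivity improving operators and hypercontractivity, \emph{Math. Z.} 180 (1982).

\bibitem{BJ} C. Borell and S. Janson, Converse hypercontractivity, \emph{S\'eminaire d'Initiation \`a l'Analyse} (1981/82).

\bibitem{BDM} A. Budhiraja, P. Dupuis and V. Maroulas, Variational representations for continuous time processes, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 47 (2011).

\bibitem{CE} Y. Chen and R. Eldan, Localization schemes: a framework for proving mixing bounds for Markov chains, \emph{FOCS} 2022.

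\bibitem{EOR} N. D. Elkies, A. M. Odlyzko and J. A. Rush, On the packing densities of superballs and other bodies, \emph{Invent. Math.} 105 (1991).

\bibitem{FP} H. L. Frisch and J. K. Percus, High dimensionality as an organizing device for classical fluids, \emph{Phys. Rev. E} 60 (1999).

\bibitem{FRW} H. L. Frisch, N. Rivier and D. Wyler, Classical hard-sphere fluid in infinitely many dimensions, \emph{Phys. Rev. Lett.} 54 (1985).

\bibitem{GP} D. J. Gates and O. Penrose, The van der Waals limit for classical systems. I. A variational principle, \emph{Comm. Math. Phys.} 15 (1969).

\bibitem{GJMPPS} A. G\"obel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins and L. Schiller, Uniqueness, analyticity and mixing for Gibbs point processes via spectral gaps, arXiv:2606.28009.

\bibitem{GM} B. Groh and B. Mulder, A closer look at crystallization of parallel hard cubes, \emph{J. Chem. Phys.} 114 (2001).

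\bibitem{JKR} V. Jain, F. Koehler and A. Risteski, Mean-field approximation, convex hierarchies, and the optimality of correlation rounding: a unified perspective, \emph{STOC} 2019.

\bibitem{JJP} M. Jenssen, F. Joos and W. Perkins, On the hard sphere model and sphere packings in high dimensions, \emph{Forum Math. Sigma} 7 (2019).

\bibitem{JPPS1} M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin, Non-existence probabilities and lower tails in the critical regime via Belief Propagation, arXiv:2604.04652.

\bibitem{JPPS2} M. Jenssen, W. Perkins, A. Potukuchi and M. Simkin, The replica symmetric solution for hypergraph independent sets in the critical regime, arXiv:2610.10433.

\bibitem{Kirk} T. R. Kirkpatrick, Ordering in the parallel hard hypercube gas, \emph{J. Chem. Phys.} 85 (1986), 3515.

\bibitem{KM} J. G. Kirkwood and E. Monroe, Statistical mechanics of fusion, \emph{J. Chem. Phys.} 9 (1941).

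\bibitem{KKO} Yu. Kondratiev, T. Kuna and N. Ohlerich, Spectral gap for Glauber type dynamics for a special class of potentials, \emph{Electron. J. Probab.} 18 (2013).

\bibitem{Likos} C. N. Likos, A. Lang, M. Watzlawek and H. L\"owen, Criterion for determining clustering versus reentrant melting behavior for bounded interaction potentials, \emph{Phys. Rev. E} 63 (2001).

\bibitem{MRC} Y. Mart\'inez-Rat\'on and J. A. Cuesta, Fundamental measure theory for mixtures of parallel hard cubes. II. Phase behavior of the one-component fluid and of the binary mixture, \emph{J. Chem. Phys.} 111 (1999).

\bibitem{Montanari} A. Montanari, Estimating random variables from random sparse observations, \emph{Eur. Trans. Telecommun.} 19 (2008).

\bibitem{MORSS} E. Mossel, R. O'Donnell, O. Regev, J. E. Steif and B. Sudakov, Non-interactive correlation distillation, inhomogeneous Markov chains, and the reverse Bonami--Beckner inequality, \emph{Israel J. Math.} 154 (2006).

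\bibitem{MOS} E. Mossel, K. Oleszkiewicz and A. Sen, On reverse hypercontractivity, \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{PZ} G. Parisi and F. Zamponi, Mean-field theory of hard sphere glasses and jamming, \emph{Rev. Mod. Phys.} 82 (2010).

\bibitem{RT} P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, \emph{SODA} 2012.

\bibitem{Ruelle} D. Ruelle, \emph{Statistical Mechanics: Rigorous Results}, Benjamin, 1969.

\bibitem{Weissler} F. B. Weissler, Logarithmic Sobolev inequalities and hypercontractive estimates on the circle, \emph{J. Funct. Anal.} 37 (1980).

\bibitem{XG} C. Xie and G. Ge, On the lower bound for packing densities of superballs in high dimensions, arXiv:2206.05719.

\end{thebibliography}

\end{document}
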